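# Optimal multiple-set concentration and dimension-free growth of eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gozlan and Herry proved that the $k$-th eigenvalue $\lambda_k$ of a metric probability space controls concentration around $k$ separated sets. We find the optimal form of their inequality, with equality examples for every $k$, all masses and all radii. Under nonnegative Bakry–Émery curvature we improve their rate $\sqrt{\lambda_k}$ to the optimal rate $k\sqrt{\lambda_k}$. We also prove the converse they asked for, with the optimal dependence on $k$. A main step is the inequality $\lambda_k\le C(k/l)^2\lambda_l$ for $k\ge l\ge1$, with $C$ universal. In particular, ratios of consecutive nonzero eigenvalues of such manifolds are universally bounded, as conjectured by Funano.

## 1. Introduction

Let $(E,d)$ be a metric space with a Borel probability measure $\mu$. Write $|\nabla f|$ for the local Lipschitz constant, $\|f\|$ for the $L^2(\mu)$ norm, and $B^r=\{x:d(x,B)<r\}$. Set
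$$
\mathcal E(f)=\int|\nabla f|^2d\mu,\qquad \lambda_k=\inf_W\sup_{f\in W\setminus\{0\}}\frac{\mathcal E(f)}{\|f\|^2},
$$
where $W$ runs over the $(k+1)$-dimensional spaces of bounded Lipschitz functions that inject into $L^2(\mu)$. Enlarging the class of test functions can only decrease $\lambda_k$, so the inequalities of Theorem 1 also hold for larger classes.

For disjoint Borel sets $A_1,\dots,A_k$ we write
$$
A=\bigcup_{i=1}^kA_i,\qquad a=\min_{1\le i\le k}\mu(A_i),\qquad s=1-\mu(A),\qquad \delta=\min_{1\le i<j\le k}d(A_i,A_j),
$$
with $\delta=\infty$ if $k=1$. The curvature hypothesis we use is:

**(H)** $E=M$ is a complete connected Riemannian manifold, and $\mu=e^{-V}\mathrm{vol}$ with $V$ smooth and $\mathrm{Ric}+\mathrm{Hess}\,V\ge0$.

Under (H), the $\lambda_k$ are the min–max values of $-L=-\Delta+\nabla V\cdot\nabla$. The letters $c,C$ denote positive universal constants.

### 1.1 Previous results

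The main theorem of Gozlan and Herry [GH] states that if $s\le a$ (their condition $\Delta_k$) and $0<r\le\delta/2$, then
$$
1-\mu(A^r)\le s\exp\big(-c\min(r^2\lambda_k,\;r\sqrt{\lambda_k})\big),\qquad c=\tfrac14\log5. \tag{1}
$$

Related bounds concern $k+1$ sets with masses $0<a_0\le\dots\le a_k$ and mutual distances at least $D$. Put $g=1-\sum_i a_i$. On compact manifolds, Friedman and Tillich [FT] sharpened an inequality of Chung, Grigor'yan and Yau [CGY] to
$$
\cosh^2(D\sqrt{\lambda_k})\le\frac{(1-a_0)(1-a_1)}{a_0a_1}. \tag{2}
$$
After [GH], Funano and Sakurai [FSa] proved
$$
D\sqrt{\lambda_k}\le2\log\big(e(1+g/a_0)\big). \tag{3}
$$

Let $\Lambda_k$ be the supremum of the $\Lambda\ge0$ such that
$$
1-\mu(A^r)\le s\exp\big(-\min(\Lambda r^2,\sqrt\Lambda\,r)\big)\quad\text{whenever } s\le a,\ 0<r\le\delta/2. \tag{4}
$$
Thus (1) gives $\Lambda_k\ge c\lambda_k$. Gozlan and Herry asked whether, under (H), $\lambda_k$ is conversely bounded below in terms of $k$ and $\Lambda_k$. The case $k=1$ is a theorem of E. Milman [M]. They also conjectured a Gaussian version of (1) for uniformly log-concave measures.

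In nonnegative curvature, Liu [Li] proved $\lambda_k\le Ck^2\lambda_1$, improving on Funano and Shioya [FSh]. Funano [F1] conjectured that $\lambda_{k+1}\le C\lambda_k$. For the Neumann eigenvalues of convex domains in $\mathbb R^n$, he recently proved $\lambda_k\le Cn^{10}(k/l)^2\lambda_l$ for $k\ge l$ [F2].

### 1.2 New results

**Theorem 1.** *Let $(E,d,\mu)$ be any metric probability space and let $k\ge1$.*

*(a) If $A_0,\dots,A_k$ have masses $0<a_0\le\dots\le a_k$ and mutual distances at least $D>0$, and $g=1-\sum_i a_i$, then*
$$
\cosh^2(D\sqrt{\lambda_k})\le\Big(1+\frac g{a_0}\Big)\Big(1+\frac g{a_1}\Big). \tag{5}
$$

*(b) If $A_1,\dots,A_k$ have arbitrary positive masses and $0<r\le\delta/2$, then*
$$
1-\mu(A^r)\le\frac{s}{1+\frac a{a+s}\sinh^2(r\sqrt{\lambda_k})}. \tag{6}
$$
*If $s\le a$, this holds for all $0<r\le\delta$.*

*(c) For every $k$, every $D$ and all masses, some space gives equality in (5). For every $k$, every $r$, all masses with $s>0$ and every prescribed $\lambda_k\in(0,\infty)$, some space gives equality in (6).*

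*(d) For each $k$, the best constant in (1) is $c=1/2$.*

So (6) removes the mass condition from (1). Under that condition it doubles the range of radii. It also raises the decay rate for large $r$ from about $0.4\sqrt{\lambda_k}$ to $2\sqrt{\lambda_k}$.

For $k=1$, (5) coincides with (2). For $k\ge2$ it is strictly stronger, since each factor in the numerator of (2) is decreased by $a_2+\dots+a_k$. It also gives $D\sqrt{\lambda_k}\le\log(2(1+g/a_0))$, which is less than half the bound (3).

Theorem 1 cannot be improved for general spaces. Under (H), however, one gains a factor $k$.

**Theorem 2.** *Assume (H), and put $c_0=10^{-6}$.*

*(a) For $k\ge2$ and $0<r\le\delta/2$,*
$$
\mu(A^r)-\mu(A)\ge c_0\,a\,k\,r\sqrt{\lambda_k}. \tag{7}
$$
*If moreover $s\le a$, then*
$$
1-\mu(A^r)\le s\exp\Big(-\max\big(c_0kr\sqrt{\lambda_k},\ c_0^2k^2r^2\lambda_k\big)\Big). \tag{8}
$$

*(b) For all $k\ge1$,*
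$$
c\,k^2\lambda_k\le\Lambda_k\le Ck^4\lambda_1\le Ck^4\lambda_k. \tag{9}
$$

*(c) Both powers of $k$ are optimal. The ratio $\Lambda_k/\lambda_k$ has order $k^2$ on the circle and order $k^4$ for the logistic measure on $\mathbb R$.*

Part (b) answers the question of Gozlan and Herry. If $\mathrm{Hess}\,V\ge\kappa>0$ on $\mathbb R^n$, then $\lambda_k\ge\kappa$, so (8) gives their conjectured Gaussian profile in the form $\exp(-c_0^2k^2\kappa r^2)$. The new feature there is the growth in $k$, since a Gaussian profile without it follows from Gaussian-type isoperimetry.

The proof of Theorem 2(a) rests on the following result.

**Theorem 3.** *Under (H), for all $k\ge l\ge1$,*
$$
\lambda_k\le10^9\,(k/l)^2\,\lambda_l .
$$
*The same holds for the Neumann eigenvalues of any bounded convex domain in $\mathbb R^n$.*

This proves Funano's conjecture for weighted manifolds. (He states it for Alexandrov spaces, and we do not treat singular spaces here.) It contains Liu's theorem, up to the value of the constant, and removes the factor $n^{10}$ from the upper bound of [F2]. The circle shows that $(k/l)^2$ is the optimal order. The numerical constants in Theorems 2 and 3 are not optimized.

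## 2. Proof of Theorem 1

As in [GH, FSa], we use disjointly supported test functions. The new points are their hyperbolic shape and the choice of a separate critical radius for each set.

The inequalities are trivial if $\lambda_k=0$, so fix $0<\omega<\sqrt{\lambda_k}$. Let $A_0,\dots,A_k$ have positive masses $a_i$, in any order, and mutual distances at least $D$. Put $g=1-\sum a_i$ and
$$
m_i(t)=\mu(A_i^t\setminus A_i),\qquad T_i=\{t>0:m_i(t)<a_i\sinh^2\omega t\},\qquad R_i=\inf T_i<\infty .
$$
Since $m_i$ is nondecreasing,
$$
m_i(t)\ge a_i\sinh^2\omega t\qquad(0\le t\le R_i). \tag{10}
$$

**Claim 1.** *There are $i\ne j$ with $R_i+R_j\ge d(A_i,A_j)$.*

Suppose not. Then we can choose $t_i\in T_i$ with $t_i+t_j<d(A_i,A_j)$ for all $i\neq j$. For small $\varepsilon>0$ let
$$
f_i(x)=\sinh\Big(\omega\min\big\{t_i-2\varepsilon,\ (t_i-\varepsilon-d(x,A_i))_+\big\}\Big).
$$
Both $f_i$ and $|\nabla f_i|$ vanish outside $A_i^{t_i}$, and $|\nabla f_i|=0$ on $A_i$. Everywhere we have $|\nabla f_i|^2\le\omega^2(1+f_i^2)$. Hence, for $\varepsilon$ small,
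$$
\mathcal E(f_i)-\omega^2\|f_i\|^2\le\omega^2\big(m_i(t_i)-a_i\sinh^2\omega(t_i-2\varepsilon)\big)<0 .
$$
The sets $A_i^{t_i}$ are disjoint, so $\mathcal E(f)\le\omega^2\|f\|^2$ on the span of $f_0,\dots,f_k$. This contradicts $\omega^2<\lambda_k$.

**Claim 2.** *If $i\neq j$ and $R_i+R_j\ge D$, then $a_ia_j\cosh^2\omega D\le(g+a_i)(g+a_j)$.*

Write $D=u+v$ with $0\le u\le R_i$ and $0\le v\le R_j$. The sets $A_i^u\setminus A_i$ and $A_j^v\setminus A_j$ are disjoint, and they meet none of $A_0,\dots,A_k$. By (10),
$$
g\ge g':=a_i\sinh^2\omega u+a_j\sinh^2\omega v .
$$
Since $2g'+a_i+a_j=a_i\cosh2\omega u+a_j\cosh2\omega v$, the addition formula gives
$$
4(g'+a_i)(g'+a_j)=4a_ia_j\cosh^2\omega D+(a_i\sinh2\omega u-a_j\sinh2\omega v)^2. \tag{11}
$$
This proves the claim.

**Part (a).** Combine the two claims and let $\omega\uparrow\sqrt{\lambda_k}$.

**Part (b).** Put $A_0=E\setminus A^r$ and $b=\mu(A_0)$. We may assume $b>0$. Take $D=r$, and note that $g=s-b$. Inequality (6) is a rearrangement of
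$$
ab\cosh^2(r\sqrt{\lambda_k})\le(g+a)(g+b)=(a+s-b)\,s. \tag{12}
$$
If $s\le a$ and $r\le\delta$, then $b$ and $a$ are the two smallest masses, and (12) is (5).

Now suppose $r\le\delta/2$. If the pair in Claim 1 does not contain the index $0$, then one of its two radii is at least $r$. So in all cases $R_0+R_j\ge r$ for some $j\ge1$. Claim 2 and $a_j\ge a$ give $\cosh^2\omega r\le(1+g/b)(1+g/a)$. Letting $\omega\uparrow\sqrt{\lambda_k}$ proves (12).

**Part (c).** If $g=0$, a space with $k+1$ points gives equality in (5). Otherwise, let $a,b,g,D,\omega>0$ satisfy $ab\cosh^2\omega D=(g+a)(g+b)$. By rescaling the metric we may assume $\omega=1$. Choose $u,v>0$ with $u+v=D$ and
$$
a\sinh u\cosh u=b\sinh v\cosh v=:z .
$$
On $[-u,v]$ take the measure
$$
a\,\delta_{-u}+b\,\delta_v+\rho(x)\,dx,\qquad\rho(x)=z/\cosh^2x .
$$
Its continuous part has mass $z(\tanh u+\tanh v)=a\sinh^2u+b\sinh^2v$, which equals $g$ by (11). Add $k-1$ distant isolated points carrying the remaining masses.

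We have $(\rho\coth)'=-\rho\,(1+\coth^2)$ and $\rho(v)\coth v=b$. For Lipschitz $f$ with $f(0)=0$, integration by parts therefore gives
$$
0\le\int_0^v(f'-f\coth x)^2\rho\,dx=\int_0^v(f'^2-f^2)\rho\,dx-bf(v)^2 .
$$
The analogous inequality holds on $[-u,0]$. Every $(k+1)$-dimensional space contains a nonzero $f$ vanishing at $0$ and at the $k-1$ isolated points, and this $f$ satisfies $\mathcal E(f)\ge\|f\|^2$. Thus $\lambda_k\ge\omega^2$.

For (5), take $(a,b)=(a_0,a_1)$ and let the sets be the $k+1$ atoms. For (6), take $D=r$, let $\omega^2$ be the prescribed eigenvalue, let $b$ be the corresponding right side of (6), and let $g=s-b$. The sets are then the atoms other than $v$, so $E\setminus A^r=\{v\}$. In both cases the inequality already proved forces $\lambda_k=\omega^2$, and equality holds.

**Part (d).** Put $t=r\sqrt{\lambda_k}$. If $s\le a$, the denominator in (6) is at least $h(t)=1+\frac12\sinh^2t=\frac14(3+\cosh2t)$.

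For $t\le1$ we have $h(t)\ge1+t^2/2+t^4/6\ge e^{t^2/2}$, because $e^x\le1+x+\frac23x^2$ on $[0,\frac12]$. Since $\log h$ is convex and vanishes at $0$, it follows that $\log h(t)\ge t/2$ for $t\ge1$. So $c=1/2$ is admissible.

The examples in (c) with $s=a$ and $t\to0$ exclude any larger constant, as $\log h(t)\sim t^2/2$. ∎

## 3. Long needles

In this section and the next, either (H) holds or $M$ is a bounded convex domain with normalized Lebesgue measure. We use two published theorems.

**E. Milman's theorem** [M]. *There is a universal $c_1>0$ with the following property. Under (H), if $\mu(B^r)\ge3/4$ for every Borel set $B$ with $\mu(B)\ge1/2$, then $r\sqrt{\lambda_1}>c_1$.*

The hypothesis holds for large $r$, so $\lambda_1>0$. By (6) with $k=1$, distance functions are then $\mu$-integrable. This is the moment condition required in the next theorem.

**Klartag's needle decomposition** [K, Theorems 1.4 and 1.5]. *Let $\varphi$ be bounded and measurable with $\int\varphi\,d\mu=0$. There are a $1$-Lipschitz function $u$, a measurable set $S$ outside which $\varphi=0$ a.e., a partition $(I_\alpha)$ of $S$, and a disintegration $\mu|_S=\int\mu_\alpha\,dq(\alpha)$ into probability measures, such that for $q$-a.e. $\alpha$:*

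- *$I_\alpha$ is the image of a unit-speed minimizing geodesic $\gamma_\alpha$, defined on an open interval, and $u(\gamma_\alpha(t))=t$;*
- *$\mu_\alpha$ is the image under $\gamma_\alpha$ of a smooth positive log-concave density $\rho_\alpha$;*
- *$\int\varphi\,d\mu_\alpha=0$.*

*The union of a $q$-measurable family of needles $I_\alpha$ is measurable.*

Klartag assumes $\dim M\ge2$, but dimension one is elementary. A line or an interval is a single needle. On a circle $V$ is constant, and one cuts at two antipodal points chosen so that $\varphi$ has mean zero on both arcs.

**Lemma 4.** *Let $\rho$ be a smooth positive log-concave probability density on an open interval, and let $K=\sup\rho$.*

*(i) If $f$ is bounded and Lipschitz with $\int f\rho=0$, then $K^2\int f^2\rho\le4\int f'^2\rho$.*

*(ii) Let $w\ge0$ be continuous and $p$-periodic with mean $\bar w$, where $0<p\le1/(2K)$. For every bounded Lipschitz $F\ge0$,*
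$$
\int wF\rho\ge\bar w\Big(\frac14\int F\rho-p\int|F'|\rho\Big).
$$

*Proof.* Let $\Phi$ be the distribution function of $\rho$. The positive function $\rho\circ\Phi^{-1}$ on $(0,1)$ has derivative $(\log\rho)'\circ\Phi^{-1}$, so it is concave. Its supremum is $K$. It is therefore at least $K\min(x,1-x)$, and it exceeds $K/2$ on an interval of length at least $1/2$. Consequently
$$
\rho\ge K\min(\Phi,1-\Phi),\qquad |\{\rho>K/2\}|\ge1/(2K). \tag{13}
$$

(i) Let $t_0$ be the median of $\rho$. By Fubini's theorem and (13), $K\int|h-h(t_0)|\rho\le\int|h'|\rho$ for Lipschitz $h$. Apply this to $h=(f-f(t_0))^2$ and use Cauchy–Schwarz. This gives $K^2\int(f-f(t_0))^2\rho\le4\int f'^2\rho$, which implies (i).

(ii) On an interval $Q$ of length $p$,
$$
\int_QwF\ge p\bar w\inf_QF\ge\bar w\Big(\int_QF-p\int_Q|F'|\Big).
$$
A bounded interval $J$ of length at least $p$ is covered, up to finitely many points, by subintervals of length $p$ with multiplicity at most $2$. Hence
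$$
2\int_JwF\ge\bar w\Big(\int_JF-2p\int_J|F'|\Big).
$$
By (13), this applies to $J=\{\rho>y\}$ for $0<y<K/2$. Integrate in $y$, and use
$$
\rho/2\le\int_0^{K/2}1_{\{\rho>y\}}\,dy\le\rho . \qquad∎
$$

**Lemma 5.** *Let $\varphi$ be a bounded Lipschitz function on $M$ with mean zero, and let $K>0$. There are a $1$-Lipschitz function $u$ and a measurable set $G$ such that:*

*(i) $\int_{M\setminus G}\varphi^2d\mu\le4\mathcal E(\varphi)/K^2$;*

*(ii) the image of $\mu|_G$ under $u$ has a density bounded by $K$;*

*(iii) for every continuous $p$-periodic $w\ge0$ with $0<p\le1/(2K)$, and every bounded Lipschitz $f$,*
$$
\int w(u)f^2d\mu\ge\bar w\Big(\frac14\int_Gf^2d\mu-2p\,\|f\|\,\mathcal E(f)^{1/2}\Big).
$$

*Proof.* Take the needle decomposition for $\varphi$, and let $K_\alpha=\sup\rho_\alpha$. This is measurable in $\alpha$, being the supremum of $\mu_\alpha(x<u<y)/(y-x)$ over rationals $x<y$. Let $G$ be the union of the needles with $K_\alpha\le K$. Then (ii) is immediate.

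Note that $|(f\circ\gamma_\alpha)'|\le|\nabla f|\circ\gamma_\alpha$ for Lipschitz $f$. Integrating Lemma 4(i) over the needles with $K_\alpha>K$ gives (i). For (iii), integrate Lemma 4(ii) with $F=(f\circ\gamma_\alpha)^2$ over the needles in $G$, and apply Cauchy–Schwarz. ∎

## 4. Proof of Theorem 3

We find a single needle decomposition that suits a fixed proportion of the first $l$ modes at once. We then multiply those modes by periodic bumps in the needle coordinate $u$.

By Rademacher's theorem, $\mathcal E$ is a quadratic form on Lipschitz functions. Fix $\lambda>\lambda_l$. There is an $l$-dimensional space $W_0$ of bounded Lipschitz functions of mean zero on which $\mathcal E(f)\le\lambda\|f\|^2$. Let $f_1,\dots,f_l$ be an orthonormal basis of $W_0$, and put $F=(l^{-1}\sum f_i^2)^{1/2}$. Then $\|F\|=1$.

**Step 1: choice of the needles.** Let $\xi_1,\dots,\xi_l$ be independent standard Gaussian variables and $\varphi_\xi=\sum\xi_if_i$. Then
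$$
\mathbb E\int|\varphi_\xi|F\,d\mu=\sqrt{2l/\pi},\qquad\mathbb E\|\varphi_\xi\|\le\sqrt l .
$$
So some $\varphi\in W_0$ satisfies $\|\varphi\|=1$ and $\int|\varphi|F\,d\mu\ge\sqrt{2/\pi}$.

Apply Lemma 5 to $\varphi$ with $K=24\sqrt\lambda$. By Cauchy–Schwarz on $G$ and on its complement,
$$
\sqrt{2/\pi}\le\|F1_G\|+\|\varphi1_{M\setminus G}\|\le\|F1_G\|+\tfrac1{12}.
$$
Since $\sqrt{2/\pi}-\frac1{12}>1/\sqrt2$, we get $\sum_i\int_Gf_i^2\,d\mu\ge l/2$.

**Step 2: a large good subspace.** The quadratic form $f\mapsto\int_Gf^2d\mu$ on $W_0$ has eigenvalues in $[0,1]$ and trace at least $l/2$. Let $W$ be the span of its eigenvectors with eigenvalue at least $1/4$, and let $N=\dim W$. Then $l/2\le N+(l-N)/4$, so $N\ge l/3$.

Put $p=1/(64\sqrt\lambda)$, which is at most $1/(2K)$. By Lemma 5(iii), for every continuous $p$-periodic $w\ge0$,
$$
\int w(u)f^2d\mu\ge\bar w\Big(\frac1{16}-\frac1{32}\Big)\|f\|^2=\frac{\bar w}{32}\|f\|^2\qquad(f\in W). \tag{14}
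$$

**Step 3: multiplying the dimension.** Let $m=\lceil6k/l\rceil\le7k/l$. For $1\le j\le m$, let $\psi_j$ be the $p$-periodic function equal to $|\sin(\pi mt/p)|$ on $[(j-1)p/m,\,jp/m]$ and to $0$ on the rest of $[0,p]$. The mean of $\psi_j^2$ is $1/(2m)$, and $\psi_i\psi_j=0$ for $i\ne j$.

Give $W^m$ the Euclidean norm $|h|^2=\sum_j\|h_j\|^2$, and define
$$
Th=\sum_{j=1}^m\psi_j(u)\,h_j .
$$
The function $Th$ is bounded and Lipschitz. By (14),
$$
\|Th\|^2\ge\frac{|h|^2}{64m}. \tag{15}
$$
In particular $T$ is injective.

**Step 4: the energy.** The gradient of a Lipschitz function vanishes a.e. on its zero set. Hence, almost everywhere,
$$
\sum_j\psi_j(u)^2\le1,\qquad\sum_j|\nabla(\psi_j\circ u)|^2\le(\pi m/p)^2 .
$$
Let $e_1,\dots,e_N$ be an orthonormal basis of $W$. The nonnegative quadratic form $h\mapsto\mathcal E(Th)$ on $W^m$ has trace
$$
\sum_{i,j}\mathcal E\big(\psi_j(u)e_i\big)\le2N\big(\lambda+(\pi m/p)^2\big)\le81000\,Nm^2\lambda .
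$$
So more than half of its $Nm$ eigenvalues are at most $162000\,m\lambda$. Since $Nm/2\ge k$, the corresponding eigenvectors span a space of dimension at least $k+1$. For $h$ in this space, (15) gives
$$
\mathcal E(Th)\le64\cdot162000\,m^2\lambda\,\|Th\|^2\le10^9(k/l)^2\lambda\,\|Th\|^2 .
$$
Thus $\lambda_k\le10^9(k/l)^2\lambda$. Let $\lambda\downarrow\lambda_l$. ∎

## 5. Proof of Theorem 2

### Part (a)

We combine Ledoux's proof of Buser's inequality with the standard disjoint-support estimate from the easy direction of higher-order Cheeger inequalities, and then apply Theorem 3.

Let $P_t=e^{tL}$, with Markov kernel $p_t(x,dy)$. Under (H), Ledoux's inequality ([Le]; see also [M, Section 2]) states that
$$
\int|f-P_tf|\,d\mu\le\sqrt{2t}\int|\nabla f|\,d\mu
$$
for bounded Lipschitz $f$. Put
$$
Q_t(f)=\int f\,(f-P_tf)\,d\mu=\frac12\iint(f(x)-f(y))^2\,p_t(x,dy)\,d\mu(x).
$$

We may assume $a>0$. Let $m_i=\mu(A_i^r\setminus A_i)$, and label the sets so that $m_1\le\dots\le m_k$. The functions $g_i=(1-d(\cdot,A_i)/r)_+$ take values in $[0,1]$ and vanish outside the disjoint sets $A_i^r$. They satisfy $\|g_i\|^2\ge a$ and, by Ledoux's inequality, $Q_t(g_i)\le\sqrt{2t}\,m_i/r$.

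Fix $1\le j\le k-1$ and let $f=\sum_{i\le j+1}z_ig_i$. For any $x,y$, at most two of the differences $g_i(x)-g_i(y)$ are nonzero. Therefore
$$
Q_t(f)\le2\sum_{i\le j+1}z_i^2Q_t(g_i)\le\frac{2\sqrt{2t}\,m_{j+1}}{ar}\|f\|^2 .
$$
The spectral projection of $-L$ on $[0,\lambda_j)$ has rank at most $j$, so it annihilates some nonzero $f$ of this form. For that $f$ we have $Q_t(f)\ge(1-e^{-t\lambda_j})\|f\|^2$. Taking $t=1/\lambda_j$ gives
$$
m_{j+1}\ge\frac{1-e^{-1}}{2\sqrt2}\,ar\sqrt{\lambda_j}\ge\frac15\,ar\sqrt{\lambda_j}.
$$
By Theorem 3, $\sqrt{\lambda_j}\ge10^{-9/2}(j/k)\sqrt{\lambda_k}$. Summing over $j$,
$$
\mu(A^r)-\mu(A)=\sum_i m_i\ge\frac{10^{-9/2}}5\cdot\frac{k-1}2\,ar\sqrt{\lambda_k}\ge c_0\,akr\sqrt{\lambda_k}.
$$
This is (7).

Now suppose $s\le a$, and put $x=c_0kr\sqrt{\lambda_k}$. By (7), $ax\le s\le a$, so $x\le1$. Hence
$$
1-\mu(A^r)\le s(1-x)\le se^{-x}=se^{-\max(x,x^2)},
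$$
which is (8).

### Part (b)

The lower bound in (9) follows from (8) for $k\ge2$, and from Theorem 1(d) for $k=1$.

For the upper bound, suppose (4) holds for some $\Lambda>0$. If $k=1$, apply Milman's theorem with $r=1/\sqrt\Lambda$. So let $k\ge2$. We construct $k$ sets whose union expands slowly.

Put $r_0=c_1/\sqrt{\lambda_1}$. By Milman's theorem there is a set $B$ with $\mu(B)\ge1/2$ and $\mu(M\setminus B^{r_0})>1/4$. Let $\varphi$ be $\min(1,d(\cdot,B)/r_0)$ minus its mean. Then
$$
|\varphi|\le1,\qquad\mathcal E(\varphi)\le r_0^{-2},\qquad\|\varphi\|^2\ge\mu(B)\,\mu(M\setminus B^{r_0})\ge\tfrac18 .
$$
Apply Lemma 5 with $K=8/r_0$. By part (i) of that lemma,
$$
\beta:=\mu(G)\ge\int_G\varphi^2d\mu\ge\tfrac1{16}.
$$
Let $\nu$ and $\nu'$ be the images under $u$ of $\mu$ and $\mu|_G$. Then $\nu'\le\nu$, and $\nu'$ has mass $\beta$ and density at most $K$.

Put $n=16(2k-1)$, $N=(2k-1)n$ and $r=\beta/(4NK)$. Partition $\mathbb R$ into $N$ consecutive intervals of $\nu'$-mass $\beta/N$. Each has length at least $4r$. Group them into $2k-1$ consecutive blocks of $n$ intervals. In each of the $k-1$ even-numbered blocks, choose an interval $J_j$ of least $\nu$-mass.

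Removing $J_1,\dots,J_{k-1}$ from $\mathbb R$ leaves $k$ intervals, each containing an odd-numbered block. Let $A_1,\dots,A_k$ be their preimages under $u$. Since $u$ is $1$-Lipschitz, $\delta\ge4r$. Moreover
$$
0<s=\sum_j\nu(J_j)\le\frac1n\le\frac\beta{2k-1}\le a .
$$
So (4) applies to these sets at radius $r$.

If $u(x)$ lies in $J_j$ at distance at least $r$ from both endpoints, then $x\notin A^r$. Hence
$$
1-\mu(A^r)\ge(k-1)\Big(\frac\beta N-2rK\Big)=\frac{k-1}{2k-1}\cdot\frac\beta{2n}\ge\frac s{96}.
$$
Comparing with (4) gives $\min(\Lambda r^2,\sqrt\Lambda\,r)\le\log96<5$. Therefore
$$
\sqrt\Lambda\le\frac5r=\frac{20NK}\beta\le Ck^2\sqrt{\lambda_1}.
$$

### Part (c)

On the circle, $\lambda_k=\lceil k/2\rceil^2\lambda_1$. So (9) gives $ck^2\lambda_k\le\Lambda_k\le4Ck^2\lambda_k$. In particular, the factor $k$ in (7) and (8) is of optimal order.

The logistic density $\rho(x)=1/(4\cosh^2(x/2))$ satisfies (H) and $|(\log\rho)'|\le1$. The test functions $\sin(\pi x)1_{[j,j+1]}(x)$, $j=0,\dots,k$, show that $\lambda_k\le e\pi^2$ for every $k$. If $\Phi$ is the distribution function, then
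$$
\rho(x)=\Phi(x)(1-\Phi(x))\ge\tfrac14\,\mu\{y:|y|\ge|x|\}.
$$

Let $A_1,\dots,A_k$ satisfy $0<s\le a$, and let $0<r\le\delta/2$. Let $x_j$ be a point of $\overline{A_j}$ nearest to $0$, and label the sets so that $|x_1|\ge\dots\ge|x_k|$. The sets $A_1,\dots,A_j$ lie in $\{|y|\ge|x_j|\}$, so $\rho(x_j)\ge ja/4$.

At most one of the disjoint sets $A_j^r$ contains $0$. For every other $j$, the open interval of length $r$ running from $x_j$ towards $0$ lies in $A_j^r\setminus A_j$, and $\rho\ge\rho(x_j)$ on it. Thus
$$
\mu(A^r)-\mu(A)\ge\frac{ar}4\sum_{j=1}^{k-1}j\ge\frac{k(k-1)}8\,sr .
$$
It follows that $\Lambda_k\ge k^2(k-1)^2/64$. Together with $\lambda_k\le e\pi^2$ and (9), this shows that $\Lambda_k/\lambda_k$ has order $k^4$. ∎
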